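# Delocalisation of integer height functions with arbitrary convex potentials on periodic planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lammers proved that an integer height function with an even convex potential $V$ is delocalised on a periodic planar graph of maximum degree three if $V(1)\le V(0)+\log 2$. We remove the degree restriction. On every periodic planar graph it suffices that $V(L)\le V(0)+\log2$, where $L$ depends only on the maximum degree and face size. No growth or positivity condition on $V$ is needed. Thus every finite even convex potential, including $|k|^p$ with $p>2$, is delocalised at high temperature. We also prove that uniform integer $K$-Lipschitz functions on $\mathbb Z^2$ are delocalised for every $K\ge2$.

## 1. Introduction

### Setting

A *periodic planar graph* is a connected simple graph $G$ with a locally finite plane embedding that is invariant under a rank-two lattice $\mathcal L$ of translations. The words "invariant" and "ergodic" refer to $\mathcal L$. We call $G$ *$d$-bounded* if all degrees are at most $d$ and every face has at most $d$ boundary edges. Every periodic planar graph is $d$-bounded for some $d$.

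A *potential* is an even convex function $V:\mathbb Z\to[0,\infty]$ with $V(0)=0$ such that $w=e^{-V}$ is summable. An integer function $\phi$ on the vertices is *admissible* if $w(\phi_x-\phi_y)>0$ on every edge. A *Gibbs measure* is a law on admissible functions whose conditional law in each finite set, given the heights outside, is proportional to $\prod_{xy}w(\phi_x-\phi_y)$. As in [1], $V$ is *delocalised* on $G$ if there is no invariant Gibbs measure.

The *uniform $K$-Lipschitz model* is the case $w=\mathbf 1_{[-K,K]}$.

### Previous results

Fröhlich and Spencer [2] proved high-temperature delocalisation for the discrete Gaussian and solid-on-solid models on $\mathbb Z^2$. Lammers [1] treated every potential with $V(1)\le\log2$, but only on graphs of maximum degree three. Later work reaches higher degree for special potentials.

- Lammers and Ott [3] treat periodic planar graphs of maximum degree $m$ when $|V(k+1)-V(k)|\le(\log2)/m$ for all $k$.
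- Aizenman, Harel, Peled and Shapiro [4], and van Engelenburg and Lis [5], transfer [1] to $\mathbb Z^2$ by correlation inequalities. This covers certain Gaussian mixtures, including the Gaussian and Bessel weights.
- Ott and Schweiger [6] treat $\beta|k|^p$ with $0<p\le2$ on $\mathbb Z^2$. Dario, van Engelenburg and Garban [7] treat general mixtures of centred Gaussians. Both work at high temperature and obtain logarithmic variance bounds.

The potentials in this list grow at most quadratically.

For Lipschitz functions beyond degree three, the case $K=1$ on the triangular lattice is understood through the loop $O(2)$ model [8, 9], and a recent preprint [10] gives its scaling limit. Karrila [11] made [1] quantitative for $K=1$ on the honeycomb lattice. On $\mathbb Z^2$, delocalisation is known for graph homomorphisms [12] and for real-valued Lipschitz functions [13].

To my knowledge, delocalisation on $\mathbb Z^2$ was not known for $\beta|k|^p$ with any $p>2$ and $\beta>0$, or for the uniform integer $K$-Lipschitz model with any $K$.

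### New results

**Theorem 1.** *For every $d$ there is an integer $L=L(d)$ such that every potential with*
$$V(L)\le\log2$$
*is delocalised on every $d$-bounded periodic planar graph.*

In particular, on every periodic planar graph:

- if $V$ is any finite potential, then $\beta V$ is delocalised for all small $\beta>0$;
- the uniform $K$-Lipschitz model is delocalised for all $K\ge L$.

One cannot take $L=1$ in general: [1, §4.2] gives a periodic planar graph on which uniform $1$-Lipschitz functions are localised. On the square lattice a sharper count is possible.

**Theorem 2.** *The uniform $K$-Lipschitz model on $\mathbb Z^2$ is delocalised for every $K\ge2$.*

**Corollary 3.** *In the setting of either theorem, let $\Lambda_n$ be the set of vertices in $[-n,n]^2$, and let $\gamma_n$ be the model on $\Lambda_n$ with zero boundary values. For every $k$,*
$$\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\gamma_n(|\phi_x|\le k)\longrightarrow0 .$$
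*In particular, the average of $\operatorname{Var}_{\gamma_n}(\phi_x)$ over $\Lambda_n$ tends to infinity.*

As in [1], no rate of divergence is obtained. The constant $L(d)$ is effective but very large, so [1] remains sharper on cubic graphs. The case $K=1$ on $\mathbb Z^2$ is not settled here.

### Method

If an invariant Gibbs measure exists, a reflection argument shows that certain "strong" edges at nonnegative heights percolate, and so do their mirror images at nonpositive heights. On a cubic graph these two percolations can be prevented from crossing, which is the contradiction behind [1]. At higher degree they can cross at vertices of height zero.

We remove the crossings by a differential inequality in the style of Aizenman and Grimmett [14]. The difficulty is that the surface may be frozen near a pivotal point, so that no local modification is available. We therefore define the percolation using the surface *folded* at a level $t$. Reflections in $t$ then preserve the percolation, which lets us assume that nearby heights are at most $t$. A maximum principle shows that, under this ceiling, the surface is unlikely to be frozen.

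The reflections are those of Sheffield [15] and Cohen-Alloro and Peled [16]. The fair coins and the final appeal to non-coexistence follow [1]. A related passage from cable-graph percolation to level-set percolation appears, for the Gaussian free field in dimensions at least three, in [17].

## 2. Preliminaries

Throughout, $w(1)>0$. A set *percolates* if it has an infinite connected component.

### Quoted results

**Fact A** ([15]; [1, §3, Steps 1–3], which use no degree bound). *If an invariant Gibbs measure exists, then there is an ergodic Gibbs measure $\mu$ with the following properties.*

- *It is positively associated.*
- *Each $\phi_x$ has a log-concave law with mean $0$.*
- *Almost surely $\{\phi\ge0\}$ and $\{\phi\le0\}$ percolate, while $\{\phi\ge1\}$ and $\{\phi\le-1\}$ do not.*

We call such a measure *centred*. The image of a centred measure under $\phi\mapsto-\phi$ is centred.

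**Fact B** ([15, Chapter 9]; see also [18, Theorem 1.5]). *On a periodic planar graph, no ergodic positively associated site percolation has, almost surely, exactly one infinite open cluster and exactly one infinite closed cluster.*

**Fact C** (Burton–Keane [19]). *In an invariant site percolation on a periodic planar graph, almost surely no cluster can be split into three or more infinite pieces by deleting finitely many sites.*

A *cell* is a vertex, edge or face of $G$. Two cells are adjacent if one lies in the boundary of the other. The resulting periodic planar graph $\mathbb T$ is the graph of the barycentric subdivision of $G$. Its cycle space is generated by triangles, which gives the following standard fact.

**Fact D** (see [20]). *Let $X$ be a finite connected set of cells. The cells that are adjacent to $X$ and lie in the infinite component of $\mathbb T\setminus X$ form a connected set.*

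### Reflections

For $\alpha,\beta\ge0$, both in $\mathbb Z$ or both in $\mathbb Z+\frac12$, with $w(\alpha-\beta)>0$, put
$$\kappa(\alpha,\beta)=\frac{w(\alpha+\beta)}{w(\alpha-\beta)}\in[0,1].$$
The ratio $w(k+1)/w(k)$ is nonincreasing on the support of $w$. Also, since $w(1)>0$, comparable pairs in the domain of $\kappa$ are joined by increasing unit steps within that domain. Hence
$$\kappa\text{ is nonincreasing},\qquad \kappa(\alpha,\beta)\le w(2\min(\alpha,\beta)).\tag{1}$$
Convexity also gives $w(j+k)\le w(j)w(k)$ for $j,k\ge0$.

Fix $m\in\frac12\mathbb Z$. Given $\phi$, declare each edge *$m$-cut* independently. For an edge with heights $a,b$, the probability is $1$ if $(a-m)(b-m)\le0$, and $\kappa(|a-m|,|b-m|)$ otherwise. Both ends of an uncut edge lie strictly on the same side of $m$.

**Lemma 4.** *Let $\phi$ have a Gibbs law and let $X$ be a finite vertex set. On the event that all edges leaving $X$ are $m$-cut, replacing $\phi$ by $2m-\phi$ on $X$, while keeping the set of cut edges, preserves the joint law.*

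*Proof.* A cut edge has weight $\min\{w(a-b),w(a+b-2m)\}$, which is unchanged by reflecting either end. An uncut edge has weight $w(a-b)$ minus this minimum, which is unchanged by reflecting both ends. ∎

Define
$$q(a,b)=1-\kappa(|a|+\tfrac12,|b|+\tfrac12)=1-\frac{w(|a|+|b|+1)}{w(a-b)}\qquad\text{if }ab\ge0,$$
and $q(a,b)=0$ if $ab<0$. An edge is *strong* if its heights $a,b$ are nonnegative and it is not $(-\frac12)$-cut. Given $\phi$, edges with nonnegative heights are strong independently, with probability $q(a,b)$.

**Lemma 5.** *Under a centred measure, every sufficiently large ball contains, with positive probability, both the start of an infinite strong path and the start of an infinite path in $\{\phi\le0\}$.*

*Proof.* By Fact A it suffices to show that strong edges percolate with positive probability. Suppose not, and fix a vertex $o$. When $\phi_o\ge0$, the cluster of $o$ formed by edges that are not $(-\frac12)$-cut is finite. Reflecting it by Lemma 4 gives
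$$\mu(\phi_o=k)\le\mu(\phi_o=-1-k)\qquad(k\ge0).$$
So $\phi_o$ has mean at most $-\frac12$, a contradiction. ∎

### A criterion for delocalisation

A *balanced rule* assigns to each cell $c$ and admissible $\phi$ a number $\pi_c(\phi)\in[0,1]$. We require that it be translation covariant, depend only on heights within a bounded distance of $c$, be nondecreasing in $\phi$, and satisfy
$$\pi_c(-\phi)=1-\pi_c(\phi).$$
Given $\phi$, the rule opens each cell $c$ independently with probability $\pi_c(\phi)$.

**Lemma 6.** *Suppose that the open cells of some balanced rule percolate in $\mathbb T$ with positive probability under every centred measure. Then $V$ is delocalised.*

*Proof.* Otherwise there is a centred measure $\mu$. Realise the open set as $\sigma=\{c:Y_c<\pi_c(\phi)\}$, with independent uniform variables $Y_c$. It is ergodic and positively associated. Apply the hypothesis to $\mu$ and to its image under $\phi\mapsto-\phi$. This shows that both the open and the closed cells percolate almost surely. By Fact B and symmetry, we reach a contradiction once we show that the infinite open cluster is unique.

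Let $S$ be a finite set of cells, and let $|x|$ denote graph distance from a fixed vertex. Put $\phi'_x=\max(\phi_x,n-|x|)$. This function is admissible because $w(1)>0$. The heights have uniformly exponential tails, so by Borel–Cantelli $\phi'$ differs from $\phi$ at only finitely many vertices. By the Gibbs property, its law is absolutely continuous with respect to $\mu$.

For large $n$ we have $\phi'\ge0$ near $S$, so $\pi_c(\phi')\ge\pi_c(0)=\frac12$ for $c\in S$. Replace $\phi$ by $\phi'$, and halve $Y_c$ for $c\in S$. This produces a set $\sigma'\supset\sigma\cup S$, with $\sigma'\setminus\sigma$ finite, whose law is absolutely continuous with respect to that of $\sigma$.

Take $S$ to be a large ball. The number of infinite open clusters is almost surely constant. If it is finite and at least two, the modification lowers it with positive probability, which is impossible. If it is infinite, the modification merges three infinite clusters with positive probability, contradicting Fact C. ∎

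## 3. Proof of Theorem 1

In this section $C$ denotes constants that depend only on $d$.

### 3.1 Scales

Let $M\ge2$ be an integer, to be chosen in terms of $d$. Set
$$R=d+2,\qquad I=(d+1)R,\qquad n_i=M^{I+1-i}\quad(0\le i\le I),\qquad L=(M+1)n_0 .$$
Assume $w(L)\ge\frac12$, and define
$$T_i=\inf\{k\ge0:\ w(k+n_i)<w(k)/2\}\in\mathbb N\cup\{\infty\}.$$
Then $Mn_0<T_0\le T_1\le\dots\le T_I$. By log-concavity,
$$w(k+n_i)\ge \tfrac12w(k)\quad(0\le k<T_i),\qquad w(k+n_i)\le\tfrac12w(k)\quad(k\ge T_i).\tag{2}$$
Since $n_I=M$, log-concavity also gives
$$q(0,b)=1-\frac{w(b+1)}{w(b)}\le1-2^{-1/M}\le\frac1M\qquad(0\le b<T_I).\tag{3}$$
If $T_0<\infty$, then $2T_0-1\ge T_0+Mn_0$, so
$$w(2T_0-1)\le2^{-M}.\tag{4}$$

The *folding level* is $t=RT_{dR}$ if $T_I<\infty$, and $t=\infty$ otherwise.

### 3.2 An interpolating percolation

Sample $\phi$ from a centred measure, together with its $t$-cut edges, now simply called *cut*. The folded surface is
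$$h=\min(\phi,\,2t-\phi).$$
It is admissible, and $h\le\phi$. If $t=\infty$, then $h=\phi$ and no edge is cut.

Fix $u\in[0,1]$ and $s\in[\frac14,\frac12]$. Independently, give each edge $e$ a uniform variable $U_e$ and a Bernoulli$(u)$ mark $\xi_e$. Give each cell $c$ an independent Bernoulli$(s)$ coin $\zeta_c$. We use the following terms.

- An edge $e=xy$ is *firm* if $U_e<q(h_x,h_y)$.
- A vertex is *plus* if $h>0$ there and *minus* if $h<0$. An edge is plus (respectively minus) if it is firm and both its ends are plus (respectively minus). All other cells, including all faces, are *neutral*.
- An edge $e=xy$ is a *defect* if it is cut, or if it is firm and $\min(h_x,h_y)=0$. A defect $e$ is *active* if $\xi_e=1$.
- The set $S_e$ consists of $e$, the faces adjacent to $e$, and the ends of $e$ at which $h=0$.

The set of open cells is
$$\sigma=\{\text{plus cells}\}\ \cup\ \{\text{neutral }c:\zeta_c=1\}\ \cup\bigcup_{e\text{ an active defect}}S_e .$$
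Let $A\subset\Lambda$ be finite sets of cells. Let $\mathcal E$ be the event that some path in $\mathbb T$ from $A$ to the complement of $\Lambda$ has all its cells in $\Lambda\setminus A$ open. Write $\theta(u,s)=\mathbb P(\mathcal E)$.

**Lemma 7.** *One can choose $A$ so that $\inf_\Lambda\theta(1,\frac14)>0$.*

*Proof.* Realise the strong edges as those $e=xy$ with $\phi_x,\phi_y\ge0$ and $U_e<q(\phi_x,\phi_y)$. Let $A$ be a finite connected set of cells containing a ball from Lemma 5. Work on the event of that lemma, with $u=1$. We show that the component of $A$ in $A\cup\sigma$ is infinite.

If it is finite, Fact D gives a connected set $\Gamma$ of closed cells that meets every infinite path from $A$. A closed edge is not cut, and a closed face has no cut edge on its boundary. So the vertices in the closure of a closed cell either all satisfy $\phi\le t$ or all satisfy $\phi>t$. The closures of adjacent cells share a vertex, so the same alternative holds throughout $\Gamma$. Since $\Gamma$ meets the path in $\{\phi\le0\}$, it is the first alternative. Thus $h=\phi$ at all these vertices.

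The set $\Gamma$ also meets the strong path. It cannot do so in an edge, because that edge would be plus or a defect. So it does so in a vertex $x$, and necessarily $\phi_x=0$. Let $xy$ be an edge of the strong path. It is cut if $\phi_y>t$, and otherwise it is firm with minimum height $0$. In both cases it is a defect, so $x$ is open, a contradiction. ∎

The main estimate is the following.

**Proposition 8.** *If $M$ is sufficiently large in terms of $d$, then $\partial_u\theta\le\frac14\partial_s\theta$ for all $A,\Lambda$ and all $(u,s)\in[0,1]\times[\frac14,\frac12]$.*

*Proof of Theorem 1, given Proposition 8.* By the proposition, $\theta$ is nondecreasing along the segment from $(1,\frac14)$ to $(0,\frac12)$. By Lemma 7, $\sigma$ percolates with positive probability at $(u,s)=(0,\frac12)$.

At these parameters, given $\phi$, the cells are open independently with probabilities $\pi_c(h)$, where $\pi$ is the following rule.

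- A vertex of height $a$ gets $\frac12(1+\operatorname{sgn}a)$.
- An edge with heights $a,b$ gets $\frac12(1+q(a,b))$ if $a,b>0$, gets $\frac12(1-q(a,b))$ if $a,b<0$, and gets $\frac12$ otherwise.
- A face gets $\frac12$.

By (1) this rule is balanced. Since $\pi_c(h)\le\pi_c(\phi)$, Lemma 6 applies. ∎

### 3.3 Proof of Proposition 8

For an edge $e$, let $\sigma^e$ be the open set obtained by setting $\xi_e=0$. Define the events
$$\mathcal P_e=\{\sigma^e\notin\mathcal E,\ \sigma^e\cup S_e\in\mathcal E\},\qquad \mathcal D_e=\{e\text{ is a defect}\},$$
$$\mathcal N_e=\{e\text{ is neither a defect nor minus}\}.$$

**Step 1: reduction to one edge.** Russo's formula for the independent marks and coins gives
$$\partial_u\theta=\sum_e\mathbb P(\mathcal P_e\cap\mathcal D_e),\qquad \partial_s\theta=\sum_c\mathbb P(\zeta_c\text{ is pivotal for }\mathcal E).$$
On $\mathcal P_e\cap\mathcal N_e$ we have $\sigma=\sigma^e$, and $S_e$ contains no minus cell. Switching the coins of $S_e$ to $1$, one at a time, therefore makes $\mathcal E$ occur. Hence, for some assignment of the at most five coins at $e$ and its neighbours in $\mathbb T$, one of these coins is pivotal.

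Each assignment has probability at least $4^{-5}$, and each cell is equal or adjacent to at most $d$ edges. So
$$\sum_e\mathbb P(\mathcal P_e\cap\mathcal N_e)\le4^5d\,\partial_s\theta .$$
It remains to prove, for each $e$ and all large $M$, that
$$\mathbb P(\mathcal P_e\cap\mathcal D_e)\le\frac CM\,\mathbb P(\mathcal P_e\cap\mathcal N_e).\tag{5}$$

**Step 2: imposing a ceiling.** Let $B_r$ be the set of vertices within $G$-distance $r$ of an end of $e$. Put $B=B_{2d+2}$ and $\mathcal H=\{\phi\le t\text{ on }B\}$.

Fix $J\subset B$. On the event $\{x\in B:\phi_x>t\}=J$, reflect in $t$ the union of the uncut clusters that meet $J$. This set lies in $\{\phi>t\}$, so it is finite by Fact A. It is determined by $J$ and the cut edges, so the map is injective. It preserves measure by Lemma 4. It also preserves $h$ and the cut edges, and its image lies in $\mathcal H$. Summing over $J$ gives
$$\mathbb P(\mathcal P_e\cap\mathcal D_e)\le2^{|B|}\,\mathbb P(\mathcal P_e\cap\mathcal D_e\cap\mathcal H).\tag{6}$$

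**Step 3: conditioning.** Condition on $\mathcal H$, on the set
$$W=\{x\in B_{2d+1}:\phi_x\ge1\},$$
and on the heights outside $W$. Let $F$ consist of $e$ and all edges with an end in $W$. Let $N$ consist of the edges of $F$ and their neighbours in $\mathbb T$, so that $|N|\le C$. Condition also on the cut status, $U_f$ and $\xi_f$ of every edge $f\notin F$, and on all coins outside $N$. Call the resulting law $\mathbf P$. By (6), it suffices to prove (5) for $\mathbf P$.

Under $\mathbf P$ we have $h=\phi$ on $B$. The vector $\psi=\phi|_W\in[1,t]^W$ has law proportional to $\prod_{xy\in F}w(\phi_x-\phi_y)$. Given $\psi$, the remaining variables are independent and have their original conditional laws.

The sets $S_f$, and the states of all cells outside $N$, are now deterministic. So $\mathcal P_e$ is a disjoint union of events of the form $\{N\setminus\sigma^e=Q\}$. Fix one such $Q$ of positive probability, and let
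$$\mathcal Q=\{Q\cap\sigma^e=\varnothing\}.$$
We will show that
$$\mathbf P(\mathcal Q\cap\mathcal D_e)\le\frac CM\,\mathbf P(\mathcal Q\cap\mathcal N_e).\tag{7}$$

This suffices for the following reason. All minus vertices of $N$ lie in $Q$, and $e$ is the only edge of $N$ that can be minus. So on $\mathcal Q\cap\mathcal N_e$, setting the coins of $N\setminus Q$ to $1$ gives $N\setminus\sigma^e=Q$. These coins are independent of $\mathcal Q\cap\mathcal N_e$. Thus (7) implies
$$\mathbf P(N\setminus\sigma^e=Q,\ \mathcal D_e)\le4^{|N|}\frac CM\,\mathbf P(N\setminus\sigma^e=Q,\ \mathcal N_e),$$
and summing over $Q$ gives (5).

**Step 4: the case where $e$ has heights $a,b<0$.** Here $e$ is a defect exactly when it is cut, so we may assume $t<\infty$. By (4), the probability that $e$ is cut is
$$\rho=\frac{w(2t+|a|+|b|)}{w(a-b)}\le w(2t-1)\,(1-q(a,b))\le2^{-M}(1-q(a,b)).$$
Condition on everything except the cut status of $e$, $U_e$ and $\zeta_e$. If $\mathcal Q$ is still possible, it holds whenever $\zeta_e=0$. Then $\mathcal Q\cap\mathcal N_e$ has conditional probability at least $\frac12(1-\rho)(1-q(a,b))$, while $\mathcal Q\cap\mathcal D_e$ has conditional probability at most $\rho$. This proves (7) in this case.

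**Step 5: the law given $\mathcal Q$.** From now on some end of $e$ has nonnegative height, so $\mathcal N_e$ is the complement of $\mathcal D_e$. For $f\in F$ with heights $a,b$, the probability given $\psi$ that $f$ is a defect is
$$p_f(\psi)=1-\bigl(1-\kappa(t-a,t-b)\bigr)\bigl(1-q(a,b)\mathbf 1_{\min(a,b)=0}\bigr),$$
where the $\kappa$ term is $0$ if $t=\infty$. The indicator does not depend on $\psi$. By (1), $p_f$ is nondecreasing in $\psi$.

Given $\psi$, the event $\mathcal D_e$ is independent of $\sigma^e$. Indeed, it involves $U_e$ only when $e$ has an end of height zero, and then $e$ is neutral for every value of $U_e$. Let $\nu$ be the law of $\psi$ under $\mathbf P(\,\cdot\mid\mathcal Q)$. For large $M$, (7) now follows from
$$\mathbb E_\nu[p_e]\le C/M.\tag{8}$$
If $t=\infty$, then $T_I=\infty$ and (8) follows from (3). Assume from now on that $t<\infty$.

Let $Q^+$ be the set of edges in $Q$ with both ends in $W$. Given $\psi$, the event $\mathcal Q$ is the intersection of three independent events:

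- no $f\in F\setminus\{e\}$ with $S_f\cap Q\ne\varnothing$ is an active defect;
- no edge of $Q^+$ is firm;
- the coins of the cells of $Q$, other than its minus vertices, are $0$.

The first has probability $g(\psi)=\prod_f(1-up_f(\psi))$, which is nonincreasing on admissible configurations. The second replaces the weight $w(a-b)$ of each edge of $Q^+$ by $w(a+b+1)$. The third has constant probability. Define the *drop* along an oriented edge by
$$D(x,y)=\begin{cases}\phi_x+\phi_y+1,&xy\in Q^+,\\ \phi_x-\phi_y,&\text{otherwise.}\end{cases}$$
Then
$$\nu(\psi)\ \propto\ g(\psi)\prod_{xy\in F}w(D(x,y)).\tag{9}$$

**Step 6: a large drop is usually accompanied by a large rise.** Let $x\in W$, $y\sim x$ and $0\le i<I$. Let $\mathcal U(x,y,i)$ be the set of $\psi$ such that
$$\phi_x>n_0,\qquad D(x,y)\ge T_{i+1},\qquad D(x,z)>-T_i\ \text{ for all }z\sim x .$$
We claim that
$$\nu(\mathcal U(x,y,i))\le2^d/M.\tag{10}$$

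Take $\psi\in\mathcal U(x,y,i)$ with $\nu(\psi)>0$, and take $1\le j\le n_i$. Lower $\phi_x$ by $j$ to obtain $\psi'\in[1,t]^W$. Every drop $D=D(x,z)$ decreases by $j$, and $w(D-j)\ge w(D)/2$:

- if $-T_i<D\le0$, this follows from (2);
- if $0<D<j$, then $w(D-j)\ge w(L)\ge\frac12$;
- if $D\ge j$, then $w(D-j)\ge w(D)$.

In particular $\psi'$ is admissible, and so $g(\psi')\ge g(\psi)$. Let $D'=D(x,y)-j\ge0$ be the new drop from $x$ to $y$. By (9),
$$\nu(\psi)\le2^{d-1}\,\nu(\psi')\,\frac{w(D'+j)}{w(D')}.$$
Sum over $\psi$ and $j$. For a fixed $\psi'$, the values $D'+j$ that occur are distinct and at least $k_0=\max(D',T_{i+1})$. By (2),
$$\sum_{k\ge k_0}w(k)\le2n_{i+1}w(k_0)\le2n_{i+1}w(D').$$
Hence $n_i\,\nu(\mathcal U(x,y,i))\le2^dn_{i+1}$, which is (10).

Call $\psi$ *stable* if it belongs to none of the sets $\mathcal U(x,y,i)$. By (10), $\psi$ is stable with $\nu$-probability at least $1-C/M$.

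**Step 7: a maximum principle.** Let $\psi$ be stable, $x\in B_d$ and $0\le i\le dR$. We claim that
$$\phi_x>\max(n_0,\ t-RT_i)\quad\Longrightarrow\quad D(x,y)<T_{i+R}\ \text{ for all }y\sim x.\tag{11}$$
Suppose instead that $D(x,y)\ge T_{i+R}$. Stability gives a neighbour $z_1$ with $D(x,z_1)\le-T_{i+R-1}$. An edge with a negative drop is not in $Q^+$, so
$$D(z_1,x)=\phi_{z_1}-\phi_x\ge T_{i+R-1}.$$
Apply stability at $z_1$ and repeat. We obtain a path $x,z_1,\dots,z_R$ that rises by at least $T_i$ at each step. Its vertices before $z_R$ lie in $W$, and $z_R\in B$. But then $\phi_{z_R}>t$, contradicting $\mathcal H$. This proves (11).

**Step 8: stable configurations rarely have a defect at $e$.** Let $\psi$ be stable.

First suppose that $e$ has heights $0$ and $b\ge0$. If $b>n_0$, then (11) with $i=dR$ gives $b<T_I$. If $b\le n_0$, the same bound is immediate. By (3), $q(0,b)\le1/M$.

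Next we show that both ends of $e$ have height at most $t-T_0$. This is the only place where we use pivotality. On $\mathcal P_e$, some face adjacent to $e$ has a boundary vertex or edge that is closed in $\sigma^e$. Otherwise $S_e\setminus\sigma^e$ would consist only of faces, and any path through such a face could be rerouted along its open boundary. By the choice of $Q$, it follows that some face adjacent to $e$ has on its boundary either a vertex of height at most $0$ or an edge of $Q^+$.

Suppose that an end $x_0$ of $e$ has $\phi_{x_0}>t-T_0$. In the boundary of that face, take a shortest walk $x_0,\dots,x_m$ whose last step reaches a vertex of height at most $0$ or traverses an edge of $Q^+$. Then $1\le m\le d$. Put
$$a_0=\phi_{x_0},\qquad a_{k+1}=a_k-D(x_k,x_{k+1}).$$
Thus $a_k=\phi_{x_k}$ for $k<m$, and $a_m\le0$.

We show by induction that $a_k>t-(k+1)T_{kR}$ for all $k\le m$. This holds for $k=0$. If it holds for some $k<m$, then $a_k>t-RT_{kR}$ and $a_k>2T_{dR}>n_0$. So (11) gives $D(x_k,x_{k+1})<T_{(k+1)R}$, which proves it for $k+1$. Taking $k=m$ gives $a_m>t-(d+1)T_{dR}>0$, a contradiction.

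So both heights are at most $t-T_0$. By (1) and (4), $e$ is cut with probability at most $w(2T_0)\le2^{-M}$. Altogether $p_e(\psi)\le1/M+2^{-M}$ for stable $\psi$. Together with Step 6 this proves (8), and hence Proposition 8. ∎

## 4. Proof of Theorem 2

Let $G=\mathbb Z^2$ and $w=\mathbf 1_{[-K,K]}$ with $K\ge2$. Sample $\phi$ from a centred measure. Cuts are now deterministic: an edge with heights $a,b$ is $m$-cut exactly when $|a+b-2m|\le K$. It is strong exactly when $a+b\ge K$.

Fold at level $K$, setting $h=\min(\phi,2K-\phi)$. Call an edge a *bond* if it is not $K$-cut. By the Lipschitz condition, $xy$ is a bond exactly when $h_x+h_y<K$. Both ends of a bond lie strictly on the same side of $K$. By Lemma 4, reflecting a finite bond cluster in $K$ preserves the measure. It also preserves $h$.

### The interpolation

A *saddle* is a vertex with $h=0$ whose four neighbours, in cyclic order, alternately have $h>0$ and $h<0$. Give each vertex $x$ independent marks $\xi_x\sim\mathrm{Bernoulli}(p)$ and $\zeta_x\sim\mathrm{Bernoulli}(s)$.

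- A saddle $v$ is *blocked* if $\xi_v=0$.
- An edge is *open* if its folded heights sum to at least $K$, or if it can be written as $xy$ with $h_x=K-1$, $h_y=0$ and $\zeta_x=1$.

Both ends of an open edge have $h\ge0$, and at least one has $h>0$.

For boxes $A\subset\Lambda$, a *good path* is a self-avoiding open path from $A$ to the complement of $\Lambda$ with no blocked interior vertex. Let $\theta(p,s)$ be the probability that a good path exists.

**Lemma 9.** *For large $A$, $\inf_\Lambda\theta(1,0)>0$.*

*Proof.* Work on the event of Lemma 5, with the ball contained in $A$. At $(p,s)=(1,0)$, an edge is closed exactly when $\phi_x+\phi_y<K$ or $\phi_x+\phi_y>3K$. If there is no good path, some dual circuit around $A$ crosses only closed edges.

The height sums of two edges of one face differ by at most $2K$. So the edges crossed by the circuit are all of the same kind. The infinite path in $\{\phi\le0\}$ excludes the second kind, and the infinite strong path excludes the first. ∎

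**Lemma 10.** $p\,\partial_p\theta\le(1+s)\,\partial_s\theta$.

*Proof.* Call a saddle a *bottleneck* if a good path exists and every good path has this saddle as an interior vertex. By Russo's formula, $p\,\partial_p\theta$ is the expected number of bottlenecks.

If $h_x>0$, let $m(x)$ be the number of bottlenecks adjacent to $x$. Otherwise put $m(x)=0$. Every good path uses both edges from a bottleneck to its two positive neighbours. Hence $m(x)\le2$, and
$$2p\,\partial_p\theta=\sum_x\mathbb E[m(x)].$$
If $m(x)\ge1$, then either $h_x=K$, or $h_x=K-1$ and $\zeta_x=1$.

Let $m^+(x)$ be the value of $m(x)$ after setting $\zeta_x=1$, and put
$$a_j(x)=\mathbb P\bigl(h_x=K-1,\ m^+(x)=j\bigr),\qquad j=1,2.$$
On these events $\zeta_x$ is pivotal, so $\partial_s\theta\ge\sum_x(a_1(x)+a_2(x))$. Fix $x$ and write $a_j=a_j(x)$. We split $\mathbb E[m(x)]$ into three parts.

*(i) $h_x=K-1$.* This part equals $s(a_1+2a_2)$.

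*(ii) $\phi_x=K$, and the values $0$ and $2K$ of $\phi$ do not both occur among the neighbours of $x$.* If no neighbour has $\phi=2K$, change $\phi_x$ to $K-1$. Otherwise change it to $K+1$. This map is injective and preserves admissibility, so it preserves measure.

It changes $h_x$ from $K$ to $K-1\ge1$, so the saddles are unchanged. All neighbours of $x$ have $h\ge0$, so after setting $\zeta_x=1$ the open edges are also unchanged. Therefore
$$\mathbb P(\text{case (ii)},\ m(x)=j)\le a_j\qquad(j=1,2),\tag{12}$$
and this part is at most $a_1+2a_2$.

*(iii) $\phi_x=K$, both values occur among the neighbours, and $m(x)\ge1$.* Choose coordinates in which $v=(0,0)$ is a saddle, $x=(0,1)$ and $y=(0,2)$. Then $h(\pm1,0)\le-1$, so $h(\pm1,1)\le K-1$. Thus $v$ is joined by bonds, through $(\pm1,0)$, to both $(\pm1,1)$. These three neighbours of $x$ lie strictly on the same side of $K$. Consequently $\{\phi_v,\phi_y\}=\{0,2K\}$.

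If $\phi_v=0$, then
$$K=\phi_y-K\le\phi(\pm1,2)\le\phi(\pm1,1)+K\le2K-1 .$$
So $h(\pm1,2)\ge1$. The same holds, by symmetry, if $\phi_v=2K$. Each of $y$, $(1,1)$ and $(-1,1)$ therefore has two neighbours with $h>0$ in perpendicular directions, and is not a saddle. So $v$ is the only saddle adjacent to $x$, and $m(x)=1$.

Now reflect the bond cluster of $y$ if it is finite, and otherwise reflect the bond cluster of $v$. One of the two clusters lies above $K$, so the chosen cluster is finite by Fact A. It is determined by $h$, which the reflection preserves. Hence the map is injective and preserves both the measure and $m(x)$. Afterwards all four neighbours of $x$ are on the same side of $K$, so we are in case (ii). By (12), this part is at most $a_1$.

Adding the three parts gives
$$\mathbb E[m(x)]\le(2+s)a_1+2(1+s)a_2\le2(1+s)(a_1+a_2).$$
Summing over $x$ proves the lemma. ∎

### Conclusion

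By Lemma 10, $\theta(1/(1+s),s)$ is nondecreasing in $s\in[0,1]$. Thus $\theta(\frac12,1)\ge\theta(1,0)$. By Lemma 9, at $(p,s)=(\frac12,1)$ there is, with positive probability, an infinite open path with no blocked interior vertex.

We now define a balanced rule. For a cyclically ordered quadruple $b$ of integers, let $\chi(b)=1$ if two opposite entries are both positive, and $\chi(b)=0$ otherwise. Put
$$r(b)=\tfrac12\bigl(1+\chi(b)-\chi(-b)\bigr).$$
The rule $\pi$ is as follows.

- A positive vertex gets $1$ and a negative vertex gets $0$. A vertex of height zero gets $r$ of the heights of its four neighbours.
- An edge with heights $a,b$ gets $\frac12(1+\operatorname{sgn}(a+b))$.
- A face gets $r$ of the heights of its four corners.

Apply this rule to $h$, using $\xi_v$ as the fair coin at each saddle $v$. All edges and all positive vertices of our infinite path are then open cells.

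At an interior vertex $v$ of the path with $h_v=0$, both neighbours along the path are positive. If the path goes straight, then either $\pi_v(h)=1$ or $v$ is an unblocked saddle, so $v$ is open. If the path turns, the face inside the turn has one positive diagonal and a zero on the other diagonal. That face is open and bypasses $v$.

So the rule applied to $h$ percolates with positive probability. Since $\pi_c(h)\le\pi_c(\phi)$, Lemma 6 proves Theorem 2. ∎

## 5. Proof of Corollary 3

Let $H$ be the sum of $V(\phi_x-\phi_y)$ over the edges meeting $\Lambda_n$. The partition function of $\gamma_n$ is at least $1$. Keeping only the edges of a spanning forest rooted outside $\Lambda_n$ gives
$$\gamma_n(e^{H/2})\le\sum_\phi e^{-H/2}\le\Bigl(\sum_{j\in\mathbb Z}\sqrt{w(j)}\Bigr)^{|\Lambda_n|}.$$
The last sum is finite by convexity. By Jensen's inequality, $\gamma_n(H)=O(|\Lambda_n|)$.

Suppose the conclusion fails for some $k$ along a subsequence. Average $\gamma_n$ over the translations in $\mathcal L\cap[-n,n]^2$. Take a further subsequential limit in the compact space of functions with values in $\mathbb Z\cup\{\pm\infty\}$. The limit is invariant, and it gives positive mass to $\{|\phi_x|\le k\}$ for some vertex $x$.

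The bound on $\gamma_n(H)$ makes the gradient on each edge tight under the averaged measures. So, in the limit, almost surely either all heights are finite or none is. Cylinder events with specified integer heights are both open and closed, so the Gibbs relations between them pass to the limit. Conditioning on all heights being finite therefore gives an invariant Gibbs measure. This contradicts Theorem 1 or Theorem 2.

The variance statement follows because $\gamma_n$ is symmetric under $\phi\mapsto-\phi$. ∎
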